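\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Partially positive curvature without compactness]{On partially positive curvature and rational connectedness without compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

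\begin{abstract}
Heier and Wong proved that the MRC fibration of an $n$-dimensional projective K\"ahler manifold of $k$-positive Ricci curvature has generic fibers of dimension at least $n-k+1$. We extend this theorem to non-compact manifolds. If a complex manifold has a positive line bundle of bounded geometry and a larger K\"ahler metric of uniformly $k$-positive Ricci curvature, then it is fibered, almost holomorphically, by compact rationally connected manifolds of dimension at least $n-k+1$. An analogous statement holds for holomorphic sectional curvature. For projective manifolds, it follows that $k$-positivity is needed only on a single ball, whose radius depends only on local bounds for the geometry.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

A projective K\"ahler manifold is uniruled if its total scalar curvature is positive \cite{HW12}, and rationally connected if its Ricci curvature is positive \cite{Cam,KMM}. Heier and Wong \cite[Theorem 1.1]{HW} connected these two facts: in dimension $n$, if the Ricci curvature is $k$-positive, then the generic fibers of the MRC fibration have dimension at least $n-k+1$. They obtained similar bounds from holomorphic sectional curvature. These results have since been extended to compact K\"ahler manifolds and complemented by structure theorems, notably by Yang \cite{Yang}, Matsumura \cite{Mat} and Zhang--Zhang \cite{ZZ}.

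All of this work concerns compact manifolds and relies on the uniruledness criteria of \cite{BDPP} and \cite{Ou}. For $k=1$, a complete metric with a uniform positive lower bound forces compactness, by Myers' theorem. For $k\geq 2$ it does not, and then it is not even clear that the manifold contains a compact curve. The purpose of this paper is to show that the rationally connected fibers are still there.

We replace projectivity by the following notion. A {\it bounded polarization} of a connected complex manifold $M$ is a hermitian holomorphic line bundle $L$ with positive curvature form $\omega_0$ and with the following property, for some constant $c$. Every point of $M$ is the center of a holomorphic chart onto the unit ball in which $\omega_0$ lies between $c^{-1}$ and $c$ times the Euclidean form. Projective manifolds, their coverings, the leaves of their regular foliations, and $\CC^n$ have bounded polarizations. So does every complete K\"ahler manifold with integral K\"ahler class, positive injectivity radius, and curvature bounded together with each of its derivatives \cite[Proposition 1.2]{TY}. A K\"ahler metric with form $\omega$ is called {\it dominating} if $\omega\geq c'\omega_0$ for some constant $c'>0$.

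A manifold with a bounded polarization has an MRC fibration whose generic fibers are compact and rationally connected, possibly points (Proposition \ref{mrc}). Our main theorem bounds their dimension.

\begin{theorem}\label{thm_ricci}
Let $M$ be an $n$-dimensional complex manifold with a bounded polarization, and let $k\in\{1,\ldots,n\}$. Assume that $M$ has a dominating K\"ahler metric of uniformly $k$-positive Ricci curvature. Then a generic fiber of the MRC fibration of $M$ is a rationally connected projective manifold of dimension at least $n-k+1$.
\end{theorem}

\begin{remark}
For compact $M$ this is exactly \cite[Theorem 1.1]{HW}. No upper bound on the dominating metric or on its curvature is assumed. The product $\PP^{n-k+1}\times\CC^{k-1}$ shows that the dimension bound is sharp. For $k\geq2$, the theorem fails if domination is weakened to completeness, if the condition on charts is replaced by completeness and bounded curvature, or if the word ``uniformly'' is dropped. Examples are given in Section \ref{examples}.
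\end{remark}

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{thm_ricci}, there is no dominant meromorphic map from $M$ to a non-uniruled projective manifold of dimension at least $k$. If $k=2$ and $M$ is non-compact, then there is a proper holomorphic map from $M$ onto an open Riemann surface with rationally connected generic fibers.
\end{corollary}

Passing through non-compact limits also improves the theorem of Heier and Wong for projective manifolds. Their proof integrates the curvature over the whole manifold. In the next statement nothing is assumed outside one ball, however small a part of $M$ that ball may be.

\begin{theorem}\label{thm_local}
Given $n$ and positive numbers $\delta,\Lambda_0,\Lambda_1,\ldots$, there is a radius $R_0$ with the following property. Let $M$ be an $n$-dimensional projective manifold with a K\"ahler metric whose form is the curvature form of a line bundle. Assume that on some ball of radius $R_0$ the injectivity radius is at least $1/\Lambda_0$, the curvature tensor satisfies $|\nabla^jR|\leq\Lambda_j$ for all $j$, and the sum of the $k$ smallest Ricci eigenvalues is at least $\delta$. Then a generic fiber of the MRC fibration of $M$ has dimension at least $n-k+1$.
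\end{theorem}

The results of \cite[Theorems 1.5 and 1.7]{HW} have the following non-compact counterpart.

\begin{theorem}\label{thm_hsc}
The conclusion of Theorem \ref{thm_ricci} also holds if, for some $\delta>0$, the dominating K\"ahler metric satisfies one of the following conditions in place of the condition on the Ricci curvature.
\begin{enumerate}
\item The scalar curvature with respect to every $k$-dimensional tangent subspace is at least $\delta$.
\item The holomorphic sectional curvature is semi-positive, and its maximum on every $k$-dimensional tangent subspace is at least $\delta$.
\end{enumerate}
\end{theorem}

All of these results come from a substitute for the criterion of \cite{BDPP}. Call a section of $(\Omega^p_M)^{\otimes a}\otimes L^b$ {\it decomposable} if each of its values has the form $(\theta_1\wedge\ldots\wedge\theta_p)^{\otimes a}\otimes\ell$. Here $a\geq1$ and $b\geq0$.

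\begin{theorem}\label{thm_tensor}
Let $M$ have a bounded polarization $L$, and assume that the base of its MRC fibration has dimension $m\geq1$. Then for every $\varepsilon>0$ there is a non-zero bounded decomposable holomorphic section of $(\Omega^m_M)^{\otimes a}\otimes L^b$ for some $a,b$ with $b\leq\varepsilon a$. This is not true with any $p>m$ in place of $m$.
\end{theorem}

\begin{remark}
The proof borrows its starting point from the characteristic zero proof of the Miyaoka--Mori criterion by Guo and Xie \cite{GX}. From there we take the use of weighted jets in a cone, the gain of a harmonic sum (compare \cite{Dem11}), and the passage from a truncated jet to a polynomial curve. Their argument takes place over a compact curve in a projective variety and uses the equations of that variety. Here, intersection numbers are replaced by a resultant, which can be estimated pointwise, and the equations by Skoda's division theorem. We work transversally to a foliation in order to obtain the whole MRC fibration rather than a single rational curve.
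\end{remark}

\begin{remark}
It is natural to expect Theorem \ref{thm_ricci} for every K\"ahler form $\omega_0$ of bounded geometry, integral or not. For compact manifolds this is known \cite{Ou,ZZ}. We do not prove it in general, since our argument needs the sections of $L$. The radius in Theorem \ref{thm_local} is not effective.
\end{remark}

Section \ref{background} collects the definitions, the $L^2$ theory and the construction of the MRC fibration. Section \ref{proofs} begins with the proof of Theorem \ref{thm_tensor}, from which the other results are then derived.

\section{Differential and analytic geometric background material}\label{background}

\subsection{Notions of curvature}\label{curv}
Let $R$ be the curvature tensor of a K\"ahler metric. Its Ricci curvature is {\it uniformly $k$-positive} if, for some $\delta>0$, the sum of the $k$ smallest eigenvalues is at least $\delta$ everywhere. The trace of the Ricci form on any tangent subspace of dimension $m\geq k$ is then at least $\delta$.

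The holomorphic sectional curvature of a unit vector $v$ is $H(v)=R(v,\bar v,v,\bar v)$. The {\it scalar curvature with respect to a subspace} $\Sigma$ with unitary basis $e_1,\ldots,e_m$ is
$$S(\Sigma)=\sum_{i,j=1}^mR(e_i,\bar e_i,e_j,\bar e_j).$$
By Berger's lemma, $S(\Sigma)$ is $m(m+1)/2$ times the mean of $H$ over the unit sphere of $\Sigma$. Averaging over subspaces shows that a lower bound $S\geq\delta>0$ in dimension $k$ persists in all dimensions $m\geq k$. If $H\geq0$, the mean of $H$ on $\Sigma$ is at least a positive dimensional constant times its maximum, because norms on a finite-dimensional space of polynomials are equivalent. Thus condition (2) of Theorem \ref{thm_hsc} implies condition (1) with a different $\delta$.

\subsection{Bounded polarizations}
Let $M$ have a bounded polarization $L$. Norms, distances and volumes refer to $\omega_0$ unless stated otherwise. The charts show that $\omega_0$ is complete and that the volume of balls grows at most exponentially. Lelong's lower bound for the volume of analytic sets gives the following.
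\begin{equation}\label{lelong}
\parbox{0.85\textwidth}{A connected closed analytic subset of pure dimension and finite volume is compact, and its diameter is bounded in terms of its volume.}
\end{equation}
On the ball of radius $1/2$ in each chart, $\omega_0$ has a uniformly bounded potential. Hence $L$ has a holomorphic frame there whose norm is uniformly bounded above and below. We call these the {\it standard} charts and frames. In them the Cauchy estimates are uniform. A partition of unity yields an equivalent metric on $K_M$ with bounded curvature, and smooth functions $\rho_x$ with
\begin{equation}\label{rho}
|\rho_x-\dist(x,\cdot)|\leq C,\qquad -C\omega_0\leq\ddbar\rho_x\leq C\omega_0,
\end{equation}
where $C$ is independent of $x\in M$.

Let $A_j$ be the space of bounded holomorphic sections of $L^j$, and $H_j$ the space of square integrable ones. The latter tend to zero at infinity, so $H_j\subset A_j$. The next lemma is standard; for (b), compare \cite{Gro}.

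\begin{lemma}\label{L2}
After $L$ is replaced by a power, the following hold.
\begin{enumerate}
\item[(a)] $H_1$ separates points and generates $1$-jets, and $K_M^{-1}\otimes L$ has a non-zero bounded holomorphic section.
\item[(b)] There is a finite-dimensional space $W_0\subset A_1$ such that, for every finite-dimensional $W$ with $W_0\subset W\subset A_1$, a basis $s_0,\ldots,s_N$ of $W$ satisfies $\inf\sum|s_i|^2>0$ and defines a map $\varphi:M\to\PP^N$ with $\omega_0\leq C\varphi^*\omega_{FS}$ for some $C$.
\item[(c)] If $s_1,\ldots,s_N\in A_1$ and $\inf\sum|s_i|^2>0$, then $H_{j+1}=\sum s_iH_j$ for $j\geq n+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\lambda$ larger than the exponential rate of volume growth, and take the power so large that $K_M^{-1}\otimes L$ is sufficiently positive. Cut off local sections in standard charts and correct them by the $L^2$ estimates for $\bar\partial$ on complete K\"ahler manifolds \cite[Chapter VIII]{Dem}, using weights with one or two logarithmic poles. This gives (a). With the additional weight $e^{2\lambda\rho_x}$, we get sections $s_{x,0},\ldots,s_{x,n}$ whose $1$-jets at $x$ are $1,z_1,\ldots,z_n$ and which satisfy $|s_{x,i}|\leq Ce^{-\lambda\dist(x,\cdot)}$. Their $1$-jets remain uniformly independent on a ball $B(x,r_0)$ of fixed radius.

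Split a maximal $r_0$-separated subset of $M$ into finitely many $r_1$-separated subsets, and for each $i$ sum the $s_{x,i}$ over each of these subsets. The sums are bounded. For large $r_1$, the terms centered at points other than $x$ are uniformly $C^1$-small on $B(x,r_0)$. The span $W_0$ of these sums satisfies (b).

For (c), give $L$ the quotient metric defined by the $s_i$, which is equivalent to the original one. Skoda's theorem on complete K\"ahler manifolds (\cite{Sko}, \cite[VIII, \S9]{Dem}) says the following. If the curvature of a line bundle $L'$ is at least $n+1$ times that of the quotient metric, then every $L^2$ holomorphic section of $K_M\otimes L'\otimes L$ equals $\sum s_ih_i$ for $L^2$ holomorphic sections $h_i$ of $K_M\otimes L'$. We apply this to $L'=K_M^{-1}\otimes L^j$, with the quotient metric on $n+1$ of the factors.
\end{proof}

From now on $L$ is as in the lemma. By (a), compact subvarieties of $M$ are projective.

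\subsection{The MRC fibration}
A point of $M$ is {\it very general} if it avoids a suitable countable union of nowhere dense closed analytic subsets. Two points are {\it equivalent} if they are equal or are joined by a finite chain of compact rational curves. Campana's construction of the rational quotient \cite{Cam} carries over to our setting. We include the argument because the usual statements assume compactness.

\begin{proposition}\label{mrc}
There are an irreducible complex space $\bar Z$ and a meromorphic map $f:M\dashrightarrow\bar Z$ which restricts to a proper holomorphic submersion $U\to Z$ of dense Zariski-open subsets, with rationally connected projective fibers $F_x=f^{-1}(f(x))$. For very general $x$, the fiber $F_x$ is the equivalence class of $x$, and every holomorphic map $\PP^1\to\bar Z$ through $f(x)$ is constant.
\end{proposition}

\begin{proof}
Let $\Gamma_d\subset M\times M$ consist of the diagonal and the pairs joined by a chain of $L$-degree at most $d$. By \eqref{lelong}, such chains meeting a compact set stay in a relatively compact open set, which embeds in a projective space. Connected cycles with rational components form a Zariski-closed subset of the Chow variety \cite[II.2.2]{Kol}. Hence $\Gamma_d$ is analytic and proper over $M$.

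Let $r$ be the maximum over $d$ of the generic dimension of the fiber $\Gamma_d(x)$ at $x$, attained for $d=d_0$. By semicontinuity and Baire's theorem, the following holds for very general $x$: an irreducible compact subvariety through $x$ that lies in the class of $x$ has dimension at most $r$.

In the Barlet space \cite{Bar} of compact $r$-cycles, those cycles $V$ whose supports satisfy $V\times V\subset\Gamma_{2d_0}$ form an analytic subset. It has countably many irreducible components, and the universal family over each is proper over $M$ by Bishop's compactness theorem. Therefore some component $\bar Z$, with irreducible and reduced general member, has a universal family $G$ whose projection $e:G\to M$ is surjective. Let $\pi:G\to\bar Z$ be the other projection and $V_z$ the cycle corresponding to $z$.

Suppose that $V_z$ is irreducible and reduced and contains a very general point $x$. Then:
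\begin{equation}\label{isolated}
\parbox{0.85\textwidth}{If a compact subvariety $Y$ meets $V_z$ and lies in the class of $x$, then $z$ is isolated in $\pi(e^{-1}(Y))$.}
\end{equation}
Otherwise, the cycles in a component of $\pi(e^{-1}(Y))$ through $z$ would sweep out an irreducible compact variety of dimension greater than $r$, containing $x$ and lying in its class.

Taking for $Y$ a point, we see that every point of $\pi^{-1}(z)$ is isolated in its $e$-fiber. In particular $\dim G=n$, so all members through a very general $x$ are irreducible and reduced. Let $V_z$ and $V_{z'}$ be two of them. The map $e$ is open at $(z',x)$, and by \eqref{isolated} the germ of $e^{-1}(V_z)$ at this point lies in $\pi^{-1}(z')$. Thus $V_z\subset V_{z'}$ and $z=z'$. It follows that $e$ is bimeromorphic, and by Zariski's main theorem it is an isomorphism near $\pi^{-1}(z)$. So $f=\pi\circ e^{-1}$ is a proper submersion over a dense Zariski-open set $Z$.

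Taking for $Y$ a rational curve, we see that every rational curve meeting a very general fiber lies in it. Such a fiber is therefore a whole equivalence class. A rationally chain connected projective manifold is rationally connected, and this property is invariant in smooth families \cite[IV.3.10, IV.3.11]{Kol}. Hence all fibers over $Z$ are rationally connected.

Finally, pull $G$ back by a non-constant map $\PP^1\to\bar Z$ through $f(x)$. The result is projective with rationally connected general fibers, so it has a section by \cite{GHS}. This gives a rational curve that meets $F_x$ and leaves it, which is impossible for very general $x$.
\end{proof}

\section{Proof of the theorems}\label{proofs}

\subsection{Proof of Theorem \ref{thm_tensor}}
Nothing is known in advance about the behavior of $f$ at infinity. We therefore work with the largest part of its tangent distribution that can be described by bounded sections.

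Let $\KK$ be the field of meromorphic functions $s/s'$ with $s,s'\in A_j$ for some $j$. A subset $\EE\subset\KK$ has a {\it common denominator} if $\sigma\EE\subset A_j$ for some $j$ and some non-zero $\sigma\in A_j$. This property is preserved by finite unions, sums and products.

Choose $u_1,\ldots,u_n\in\KK$ with independent differentials. For $s_0,\ldots,s_n\in A_j$, the Jacobian
$$s_0^{n+1}\,d(s_1/s_0)\wedge\ldots\wedge d(s_n/s_0)$$
is a bounded section of $K_M\otimes L^{(n+1)j}$. For $u\in\KK$, the derivative $\partial u/\partial u_i$ is a quotient of two such Jacobians, and we can multiply both by a bounded section of $K_M^{-1}\otimes L$. Hence the vector fields in $\DD=\bigoplus\KK\,\partial/\partial u_i$ act on $\KK$ and preserve the property of having a common denominator.

Let $\FF\subset\DD$ consist of those vector fields that are tangent to the fibers of $f$. It is closed under Lie brackets, so it defines a foliation. Let $q$ be its rank and $p=n-q$, so that $p\geq m$. Let $\KK^\FF\subset\KK$ be the subfield annihilated by $\FF$. We fix a non-zero $s_*\in A_1$ and, when convenient, identify a section $h$ of $L^j$ with the function $h/s_*^j$.

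We also fix a map to projective space. Let $U'\Subset U$ be the preimage of a coordinate ball in $Z$. Choose a finite-dimensional $W_1\subset H_1$ with no common zero on $\overline{U'}$, and let $\varphi:M\to\PP^N$ be the immersion given by $W=W_0+W_1$. Let $O\subset\PP^N$ be the complement of the common zeros of $W_1$. Since the elements of $W_1$ tend to zero at infinity, $\varphi$ is proper over $O$. By Lemma \ref{L2}(a), we may then enlarge $W_1$ so that $\varphi^{-1}(\varphi(x))=\{x\}$ for $x\in U'$. Thus $\varphi$ identifies $U'$ with an open subset of the topological closure $\overline{\varphi(M)}$.

\begin{lemma}\label{integrals}
\leavevmode
\begin{enumerate}
\item[(a)] For each $j$ there are $h_1,\ldots,h_\mu\in H_j$, linearly independent on the germ of the leaf through a general point, such that every $h\in H_j$ has a unique expression $h=\sum_{i}\alpha_i(h)h_i$ with $\alpha_i(h)\in\KK^\FF$. The set of all $\alpha_i(h)$ has a common denominator.
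\item[(b)] There are $y_1,\ldots,y_p\in\KK^\FF$ with independent differentials.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $h_1,\ldots,h_\mu\in H_j$ are linearly independent over $\KK^\FF$. Then there are compositions $D_1,\ldots,D_\mu$ of elements of $\FF$, possibly empty, with $\det(D_{i'}h_i)\neq0$. Indeed, otherwise take a shortest $\KK$-linear relation among the families $(Dh_i)_D$, with one coefficient equal to $1$. Differentiating it shows that its coefficients lie in $\KK^\FF$.

The $h_i$ are thus linearly independent on a general leaf germ, and $\mu\leq h^0(F_x,L^j)$ for general $x$. Take $\mu$ maximal. Cramer's rule, applied to $D_{i'}h=\sum\alpha_i(h)D_{i'}h_i$, gives the common denominator. This proves (a).

Let $D\in\DD$ annihilate $\KK^\FF$, and let $x\in U'$ be very general. If $h\in H_j$ vanishes on $F_x$, then all $\alpha_i(h)$ vanish at $x$, so $Dh=\sum\alpha_i(h)Dh_i$ vanishes at $x$. Such $h$ include the products of elements of $W_1$ with equations of $\varphi(F_x)$. Hence $D(x)\in T_xF_x$, and $D\in\FF$. By linear duality over $\KK$, this proves (b).
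\end{proof}

Write $y=(y_1,\ldots,y_p)$. For very general $x\in U'$, the leaf germ at $x$ is a level set of the rational map $y|_{F_x}$. So it is the germ of an irreducible projective variety $X_x\subset F_x$ of dimension $q$, smooth at $x$. For all large $j$, the restriction $H_j\to H^0(X_x,L^j)$ is surjective, because $H_j\supset W^{j-1}W_1$. Moreover, for all large $j$, multiplication gives an exact sequence on $\PP^N$
\begin{equation}\label{presentation}
\Omega^1_{\PP^N}(1)\otimes H^0(X_x,L^j)\to\OO\otimes H^0(X_x,L^{j+1})\to L^{j+1}|_{X_x}\to0.
\end{equation}
This follows from the Koszul resolution of the diagonal and Serre vanishing. The fiber of $\Omega^1_{\PP^N}(1)$ at $\xi$ is the space $I_\xi\subset W$ of linear forms vanishing at $\xi$.

By Baire's theorem we can fix $j\geq n+2$ and a non-meager set $U''\subset U'$ such that, for $x\in U''$, the sequence \eqref{presentation} is exact and the restrictions in degrees $j$ and $j+1$ are surjective. Let $h_1,\ldots,h_\mu$ and $\alpha_1,\ldots,\alpha_\mu$ be the data of Lemma \ref{integrals}(a) in degree $j$, and $h'_1,\ldots,h'_{\mu'}$ and $\beta_1,\ldots,\beta_{\mu'}$ those in degree $j+1$. Let $\EE\subset\KK^\FF$ be the complex span of $1$ and of all values of the $\alpha_i$ and $\beta_i$. It has a common denominator $\sigma\in A_{j_0}$.

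For an integer $d\geq1$, set
$$l=C_0d,\qquad C_0=(N+1)(\mu')^{N+1}.$$
Neither $C_0$ nor $\sigma$ depends on $d$. Consider jets
$$\gamma(t)=\sum_{i=1}^l\gamma_it^i,\qquad\tau(t)=1+\sum_{i=1}^l\tau_it^i\qquad(\gamma_i\in\CC^p,\ \tau_i\in\CC).$$
Near a general point $x$, all $u\in\EE$ are holomorphic functions of $y$. Let $E_{u,i}$ be the coefficient of $t^i$ in $\tau(t)\,u(y(x)+\gamma(t))$. As $x$ varies, this is a polynomial in $(\gamma,\tau)$ with coefficients in $\KK$. It is homogeneous of degree $i$ when $\gamma_{i'}$ and $\tau_{i'}$ are given weight $i'$. We study the system
\begin{equation}\label{system}
E_{u,i}(\gamma,\tau)=0\qquad(u\in\EE,\ d<i\leq l).
\end{equation}

\begin{proposition}\label{jets}
Let $x\in U''$ be very general, and let $(\gamma,\tau)$ solve \eqref{system} at $x$, with $\gamma\neq0$. Then the first non-zero coefficient of $\gamma$ lies in $dy(T_xF_x)$.
\end{proposition}

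\begin{proof}
For $u\in\EE$, let $u^\sharp$ be the polynomial of degree at most $d$ congruent to $\tau\,u(y(x)+\gamma)$ modulo $t^{l+1}$. For $s\in W$ and $h\in H_j$ we have $\beta_i(sh)=\sum_{i'}\beta_i(sh_{i'})\alpha_{i'}(h)$. Multiplying by $\tau^2$ gives
\begin{equation}\label{exact}
1^\sharp\,\beta_i(sh)^\sharp=\sum_{i'}\beta_i(sh_{i'})^\sharp\,\alpha_{i'}(h)^\sharp
\end{equation}
modulo $t^{l+1}$. Since $2d\leq l$, this is an identity of polynomials.

Let $B_t(s)$ be the $\mu'\times\mu$ matrix with entries $\beta_i(sh_{i'})^\sharp(t)$. Let $\XX\subset\CC\times\PP^N$ be the scheme of pairs $(t,\xi)$ at which
$$B_t:I_\xi\otimes\CC^\mu\to\CC^{\mu'}$$
is not surjective, defined by the minors of size $\mu'$. Using the generators $\xi_is_{i'}-\xi_{i'}s_i$ of $I_\xi$, we see that these equations have degree at most $\mu'd$ in $t$ and degree $\mu'$ in $\xi$. The scheme $\XX$ has three properties.

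(i) {\it Its fiber $\XX_0$ is $X_x$.} Indeed, $B_0$ is the first map of \eqref{presentation}, so the minors generate the Fitting ideal of a line bundle on $X_x$.

(ii) {\it If $(t,\xi)\in\XX$ and $1^\sharp(t)\neq0$, then $\xi\in\overline{\varphi(M)}$.} Choose a row vector $v\neq0$ with $vB_t(s)=0$ for all $s\in I_\xi$. The functional $h\mapsto\sum v_i\beta_i(h)^\sharp(t)$ on $H_{j+1}$ is non-zero, as it sends $h_i'$ to $v_i1^\sharp(t)$. By \eqref{exact}, it vanishes on $I_\xi H_j$. If $\xi\notin\overline{\varphi(M)}$, this contradicts Lemma \ref{L2}(c), applied to a basis of $I_\xi$.

(iii) {\it Let $\tilde\gamma$ be an $l$-jet in $M$, based at a point of $X_x$ near $x$, with $y\circ\tilde\gamma=y(x)+\gamma$. Then $(t,\varphi(\tilde\gamma(t)))$ lies in $\XX$ modulo $t^{l+1}$.} Indeed, the row vector $v=(h_i'(\tilde\gamma))_i$ does not vanish at $t=0$, and $vB_t(s)\equiv\tau\,s(\tilde\gamma)\,(h_i(\tilde\gamma))_i$.

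By (i), the germ of $\XX$ at $(0,x)$ lies in a germ of manifold $\mathcal Y$ of dimension $q+1$, on which $t$ is a submersion with zero set $\XX_0$. We claim that the two germs are equal. If not, then at a general nearby point of $\XX_0$ the ideal of $\XX$ in $\mathcal Y$ is $(t^\lambda)$ for some $\lambda$, and $\lambda>l$ by (iii). Cutting with $q$ general hyperplanes through this point leaves an isolated point of length $\lambda$ in $\PP^1\times\PP^{N-q}$. It is an isolated zero, of multiplicity at least $\lambda$, of $N-q+1$ general linear combinations of the minors. B\'ezout's inequality \cite[\S12.2]{Ful} gives
$$\lambda\leq(N-q+1)\,\mu'd\,(\mu')^{N-q}\leq l,$$
which is a contradiction.

Let $V\subset\PP^1\times\PP^N$ be the closure of the component of $\XX$ through $(0,x)$. Its fiber $V_0=X_x$ is irreducible, and $V\to\PP^1$ is smooth at $(0,x)$. So the Stein factorization of the normalization of $V$ has a single, unramified point over $0$. Hence the general fiber $V_t$ is irreducible. By (ii), $V$ projects into $\overline{\varphi(M)}$. As $U'$ is open in this closure, the projection defines a holomorphic map $\psi$ from a neighborhood of $V_0$ to $U'$.

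Next we extend $\psi$. Let $\mathcal G$ be the irreducible component of $V\times_{\PP^N}M$ that contains the germ of the graph of $\psi$ at $(0,x)$. Over $O$, the projection $\mathcal G\to V$ is proper and finite, and it has degree one because it is injective over $U'$. Since $\omega_0\leq C\varphi^*\omega_{FS}$, the volume of $\mathcal G$ is finite. By \eqref{lelong}, applied in $\PP^1\times\PP^N\times M$, the variety $\mathcal G$ is compact. So $\psi$ extends to a meromorphic map $V\dashrightarrow M$.

For small general $t$, the map $f\circ\psi$ sends the irreducible compact variety $V_t$ into a ball, so it is constant on $V_t$. Therefore $f\circ\psi$ factors through a holomorphic map $\PP^1\to\bar Z$ sending $0$ to $f(x)$. This map is constant by Proposition \ref{mrc}. By (iii), $f\circ\tilde\gamma$ is then constant modulo $t^{l+1}$ for a lift $\tilde\gamma$ based at $x$. Since $f$ is a function of $y$ near $x$, the proposition follows.
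\end{proof}

For each $i$, select finitely many of the equations \eqref{system} that form a basis of their $\KK$-span. Wherever $\sigma\neq0$, $y$ is a submersion and the selected equations remain independent, they span all the others over $\CC$, by Cramer's rule. Let $\KK_0\subset\KK$ be the countable field generated over $\QQ$ by their coefficients. Evaluation at a very general point embeds $\KK_0$ in $\CC$, and the embedding extends to an algebraic closure $\overline{\KK}_0$.

\begin{corollary}\label{trivial}
Every solution of the selected equations over $\overline{\KK}_0$ has $\gamma=0$.
\end{corollary}

\begin{proof}
The first non-zero coefficients of $\gamma$, taken over all solutions, span a Galois-invariant subspace of $\overline{\KK}_0^{\,p}$. This subspace is spanned by vectors $\lambda\in\KK_0^p$. Given one of them, choose $D\in\DD$ with $Dy=\lambda$. By Proposition \ref{jets}, $D$ is tangent to the fibers of $f$ on a non-meager set, hence identically. So $D\in\FF$ by the definition of $\FF$, and $\lambda=0$.
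\end{proof}

We now turn this absence of solutions into a tensor. Put
$$\nu=(p+1)l,\qquad w=l!,\qquad a=w^\nu\sum_{i=1}^l\frac1i.$$
Let $\mathcal S$ be the space of complex polynomials of weighted degree $w$ in $z=(\gamma,\tau)\in\CC^\nu$, and let $T=\{\gamma=0\}\subset\CC^\nu$. For $P\in\mathcal S^\nu$, replace each variable of weight $i$ by the $i$-th power of a new variable, and let $\Res(P)$ be the classical resultant \cite[Chapter 13]{GKZ} of the $\nu$ forms of degree $w$ so obtained. It is a non-zero homogeneous polynomial of degree $\nu w^{\nu-1}$ in $P$, with integer coefficients. It vanishes exactly when $P$ has a zero $z\neq0$.

Our equations do have such zeros, inside $T$. For this reason we use the leading term of the expansion
$$\Res(P+\eta Q)=\sum_\kappa\eta^\kappa\Res_\kappa(P,Q).$$

\begin{lemma}\label{resultant}
\leavevmode
\begin{enumerate}
\item[(a)] Let $\Psi$ be a weight-preserving polynomial automorphism of $\CC^\nu$ whose linear part has determinant $J$ on the variables of each weight. Then $\Res(P\circ\Psi)=J^a\Res(P)$.
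\item[(b)] Suppose that all zeros of $P$ lie in $T$, and let $\kappa$ be minimal with $\Res_\kappa(P,\cdot)\not\equiv0$. Then $\Res_\kappa(P,Q)$ depends on $Q$ only through $Q|_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The zero set of $\Res$ is the image of a vector bundle over $\CC^\nu\setminus\{0\}$, so it is irreducible. It is preserved by all weight-preserving automorphisms, which therefore multiply $\Res$ by a character. Their group is an extension of $GL_{p+1}^{\,l}$ by a unipotent group, so the character is a product of powers of the $l$ determinants. Multiplying one of the new variables by $\lambda$ multiplies the classical resultant by $\lambda^{w^\nu}$. Hence the exponent in weight $i$ is $w^\nu/i$.

(b) Let $\mathcal N\subset\CC^\nu\times\CC^\nu$ be the fiber over $\eta=0$ of the closure of
$$\{(z,P(z)/\eta,\eta):\eta\neq0\}.$$
It has dimension at most $\nu$ and is invariant under the weighted action of $\CC^*$. For $z\neq0$, prescribing $Q(z)$ imposes $\nu$ independent conditions on $Q$. Counting dimensions modulo $\CC^*$, we find that a general $Q$ satisfies $(z,-Q(z))\notin\mathcal N$ for all $z\neq0$.

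Fix such a $Q$, and let $Q'\in\mathcal S^\nu$ vanish on $T$. Suppose that $s\mapsto\Res_\kappa(P,Q+sQ')$ is not constant. By Hurwitz's theorem, there are non-zero $\eta_i\to0$, bounded $s_i$, and unit vectors $z_i$ with
$$P(z_i)+\eta_i\bigl(Q(z_i)+s_iQ'(z_i)\bigr)=0.$$
A limit point $z$ of the $z_i$ has $P(z)=0$, hence $Q'(z)=0$. Then $(z,-Q(z))\in\mathcal N$, which is a contradiction. So $\Res_\kappa(P,Q+Q')=\Res_\kappa(P,Q)$ for general $Q$, and therefore for all $Q$.
\end{proof}

Let $P=(P_1,\ldots,P_\nu)$ consist of general $\QQ$-linear combinations of the powers $E_{u,i}^{w/i}$ of the selected equations. Each general combination lowers the dimension of every component not contained in the solution set. By homogeneity, $P$ therefore has the same zeros over $\overline{\KK}_0$ as the selected equations. Corollary \ref{trivial} and the Nullstellensatz show that the zeros of $P(x)$ lie in $T$ for very general $x\in M$. The minimal index $\kappa$ is the same at all very general points. We fix $Q\in\mathcal S^\nu$ such that $\Res_\kappa(P,Q)\in\KK$ is non-zero, and set
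$$b_0=\frac wd\,(\nu w^{\nu-1}-\kappa),\qquad\Theta=\Res_\kappa(P,Q)\,(dy_1\wedge\ldots\wedge dy_p)^{\otimes a}\otimes\sigma^{b_0}.$$
This is a non-zero meromorphic section of $(\Omega_M^p)^{\otimes a}\otimes L^b$, where $b=j_0b_0$. Moreover,
$$\frac ba\leq\frac{j_0(p+1)C_0}{\sum_{i=1}^l1/i}\longrightarrow0\qquad(d\to\infty).$$

We claim that $\Theta$ is bounded. Let $x$ be very general, and use the standard chart and frame centered at $x$ to view sections as functions. Let $\iota:(\CC^p,0)\to(M,x)$ be a coordinate $p$-plane, and let $J$ be the Jacobian determinant of $y\circ\iota$ at $0$. It suffices to bound
\begin{equation}\label{coefficient}
\sigma(x)^{b_0}J^a\Res_\kappa(P(x),Q)
\end{equation}
independently of $x$ and $\iota$. We may assume $J\neq0$. The map
$$\Psi(\gamma,\tau)=\Bigl(y(\iota\gamma)-y(x),\ \tau\,\frac{\sigma(\iota\gamma)}{\sigma(x)}\Bigr)\mod t^{l+1}$$
is as in Lemma \ref{resultant}(a), and it is the identity on $T$. Hence $Q\circ\Psi^{-1}$ agrees with $Q$ on $T$. By both parts of the lemma, \eqref{coefficient} equals
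$$\Res_\kappa\bigl(\sigma(x)^{w/d}\,P(x)\circ\Psi,\ Q\bigr).$$
The entries of the first argument are fixed linear combinations of the polynomials
$$\sigma(x)^{w/d-w/i}\,\Bigl(\text{coefficient of $t^i$ in }\tau(t)\,(\sigma u)(\iota\gamma(t))\Bigr)^{w/i}.$$
The exponents $w/d-w/i$ are positive, and the finitely many sections $\sigma$ and $\sigma u$ involved are bounded. By the Cauchy estimates, these polynomials have uniformly bounded coefficients. This proves the claim. By the Riemann extension theorem $\Theta$ is holomorphic, and by continuity it is decomposable everywhere.

It remains to show that $p=m$, which follows from the last assertion of the theorem. Suppose that for some $p>m$ there is a sequence of non-zero sections with $b/a\to0$. Choose $x\in U$ where none of them vanishes, and a very free rational curve $u:\PP^1\to F_x$ through $x$ \cite[IV.3.9]{Kol}. Then $u^*T_M$ is the sum of an ample bundle and $\OO^m$. So every summand of $u^*\Omega_M^p$ has negative degree, which forces $a\leq b\deg u^*L$. This contradiction completes the proof.\qed

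\subsection{Proof of Theorems \ref{thm_ricci} and \ref{thm_hsc} and of Corollary \ref{cor}}
We apply the maximum principle to a decomposable tensor, as Zhang and Zhang do in the compact case \cite{ZZ}. Let $g$ be the dominating metric, and suppose that the base of the MRC fibration has dimension $m\geq k$. Take $\Theta$ from Theorem \ref{thm_tensor}, and let $\rho$ be one of the functions in \eqref{rho}. Since $g$ is dominating, $|\Theta|_g$ is bounded. Hence
$$\frac1a\log|\Theta|_g^2-\varepsilon\rho$$
attains a finite maximum at some point. There, choose a $g$-unitary basis $e_1,\ldots,e_n$ such that $\Theta$ is proportional to $(e_1^*\wedge\ldots\wedge e_m^*)^{\otimes a}$. The Bochner formula gives
$$\partial_v\partial_{\bar v}\log|\Theta|_g^2\geq a\sum_{i=1}^mR(v,\bar v,e_i,\bar e_i)-b\,|v|^2_{\omega_0},$$
where $R$ is the curvature tensor of $g$. Consequently,
$$\sum_{i=1}^mR(v,\bar v,e_i,\bar e_i)\leq C\varepsilon|v|_g^2$$
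for all $v$ at this point, with $C$ independent of $\varepsilon$.

Summing over $v=e_1,\ldots,e_n$ bounds the trace of the Ricci form on $\Sigma=\operatorname{span}\{e_1,\ldots,e_m\}$ by $nC\varepsilon$. Summing over $v=e_1,\ldots,e_m$ gives $S(\Sigma)\leq mC\varepsilon$. For small $\varepsilon$, this contradicts the respective hypotheses, by Section \ref{curv}. Thus $m\leq k-1$, and both theorems follow.

A dominant meromorphic map to a projective manifold of dimension at least $k$ cannot be constant on the general $F_x$. Its target is therefore uniruled. If $k=2$ and $M$ is non-compact, then $\bar Z$ is an irreducible non-compact curve. The fibers of $e:G\to M$ are compact analytic subsets of $\bar Z$, hence finite. So $e$ is an isomorphism, and $f$ lifts to a proper holomorphic map onto the normalization of $\bar Z$.\qed

\subsection{Proof of Theorem \ref{thm_local}}
Suppose that there are counterexamples $M_i$, with the same $k$, whose balls have radii tending to infinity. By Cheeger--Gromov compactness \cite{Ham}, a subsequence of these pointed balls converges smoothly, together with the complex structures, to a complete K\"ahler manifold $M$ satisfying the same bounds everywhere.

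The line bundles with their unitary connections also converge along a subsequence. Indeed, on a good cover the Poincar\'e lemma provides convergent connection forms, and the corresponding transition functions take values in the unit circle and have convergent logarithmic derivatives. So the K\"ahler form of $M$ is the curvature form of a bounded polarization.

By Theorem \ref{thm_ricci}, the fibers $F_x\subset M$ have dimension $r\geq n-k+1$. A very free curve $u:\PP^1\to F_x$ satisfies
$$h^1(u^*T_M(-1))=0,\qquad h^1(u^*T_M(-2))=n-r.$$
In particular $H^1(u^*T_M)=0$. By the implicit function theorem \cite[Chapter 3]{MS}, $u$ is a smooth limit of holomorphic maps $u_i:\PP^1\to M_i$. By semicontinuity, for large $i$ the bundle $u_i^*T_{M_i}$ has no negative summand and at most $n-r$ trivial ones.

A small deformation of the free curve $u_i$ has the same properties and passes through a very general point of $M_i$. It therefore lies in a smooth fiber of the MRC fibration of $M_i$, whose normal bundle is trivial. Hence the base of that fibration has dimension at most $n-r\leq k-1$, contrary to the choice of $M_i$.\qed

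\subsection{Necessity of the hypotheses}\label{examples}
Both examples are metrics on $\CC^n$, $n\geq2$, which contains no compact curve. Let $s=\log|z|^2$ and $\omega=\ddbar\Phi(s)$, and write $x=\Phi'$ and $\Phi''=\chi(x)$. The determinant of the metric is $x^{n-1}\chi e^{-ns}$. Hence the Ricci eigenvalues are $\vartheta/x$, with multiplicity $n-1$, and $d\vartheta/dx$, where
$$\vartheta=n-(n-1)\frac{\chi}{x}-\frac{d\chi}{dx}.$$

First take $\chi=x(1-x)^3$ on $[0,1)$. This defines a smooth metric on $\CC^n$, which is complete because $\int^1dx/\sqrt\chi$ diverges. Its curvature is bounded, since the components in a unitary frame are linear combinations of the polynomials $\chi''$, $(\chi/x)'$ and $(x-\chi)/x^2$. With $v=1-x$, the Ricci eigenvalues are
$$n(1+v+v^2)+3v^2\geq n\qquad\text{and}\qquad3(n+3)v^2-6v>-1.$$
So the Ricci curvature is uniformly $k$-positive for every $k\geq2$. With the Euclidean polarization, only domination fails. With $\omega_0=\omega$, which is the curvature form of a metric on the trivial bundle, only the condition on charts fails.

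Next take $x=\sqrt{1+|z|^2}-1$, so that $\chi=x(2+x)/(2+2x)$. The metric is uniformly equivalent to $(1+|z|)^{-1}$ times the Euclidean one, so it is itself the curvature form of a bounded polarization. Both $\chi/x$ and $\chi'$ equal $1$ at $x=0$ and have negative derivative. Hence the Ricci curvature is positive everywhere, and only uniformity fails.

\begin{thebibliography}{BDPP}

\bibitem[Bar]{Bar} D. Barlet, {\it Espace analytique r\'eduit des cycles analytiques complexes compacts d'un espace analytique complexe de dimension finie}, Lecture Notes in Math. 482, Springer, 1975, 1--158.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, {\it The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

\bibitem[Cam]{Cam} F. Campana, {\it Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992), 539--545.

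\bibitem[De1]{Dem11} J.-P. Demailly, {\it Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011), 1165--1207.

\bibitem[De2]{Dem} J.-P. Demailly, {\it Complex analytic and differential geometry}, online book, 2012.

\bibitem[Ful]{Ful} W. Fulton, {\it Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov and A. Zelevinsky, {\it Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, {\it Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003), 57--67.

\bibitem[Gro]{Gro} M. Gromov, {\it Topological invariants of dynamical systems and spaces of holomorphic maps I}, Math. Phys. Anal. Geom. 2 (1999), 323--415.

\bibitem[GX]{GX} B. Guo and S.-Y. Xie, {\it Constructing rational curves via jets on projective varieties with non-nef canonical bundle}, with an appendix by B. Dong, G. Gao, Z. Sun and B. Wu, arXiv:2609.28465.

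\bibitem[Ham]{Ham} R. Hamilton, {\it A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995), 545--572.

\bibitem[HW1]{HW12} G. Heier and B. Wong, {\it Scalar curvature and uniruledness on projective manifolds}, Comm. Anal. Geom. 20 (2012), 751--764.

\bibitem[HW2]{HW} G. Heier and B. Wong, {\it On projective K\"ahler manifolds of partially positive curvature and rational connectedness}, Doc. Math. 25 (2020), 219--238; arXiv:1509.02149.

\bibitem[Kol]{Kol} J. Koll\'ar, {\it Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, {\it Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992), 765--779.

\bibitem[Mat]{Mat} S. Matsumura, {\it On projective manifolds with semi-positive holomorphic sectional curvature}, Amer. J. Math. 144 (2022), 747--777.

\bibitem[MS]{MS} D. McDuff and D. Salamon, {\it $J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

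\bibitem[Ou]{Ou} W. Ou, {\it A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.

\bibitem[Sko]{Sko} H. Skoda, {\it Morphismes surjectifs de fibr\'es vectoriels semi-positifs}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 577--611.

\bibitem[TY]{TY} G. Tian and S.-T. Yau, {\it Complete K\"ahler manifolds with zero Ricci curvature I}, J. Amer. Math. Soc. 3 (1990), 579--609.

\bibitem[Yan]{Yang} X. Yang, {\it RC-positivity, rational connectedness and Yau's conjecture}, Camb. J. Math. 6 (2018), 183--212.

\bibitem[ZZ]{ZZ} S. Zhang and X. Zhang, {\it Compact K\"ahler manifolds with partially semi-positive curvature}, arXiv:2504.13155.

\end{thebibliography}

\end{document}
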